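\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\varepsilon}
\newcommand{\sD}{\mathsf D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}

\title{The nodal line of second eigenfunctions of the\\ anisotropic $p$-Laplacian in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Payne's nodal line conjecture for the $p$-Laplacian, and for its anisotropic versions, in smooth convex planar domains and for every $1<p<\infty$: the nodal set of each second Dirichlet eigenfunction is an arc joining two distinct boundary points. No symmetry of the domain or of the operator is required. We also prove that, for the $p$-Laplacian in a disc, this arc is a diameter. Consequently, the second eigenvalue of the disc equals the first eigenvalue of the half-disc, and the second eigenfunction is unique up to rotations and scalar multiples.
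\end{abstract}

\section{Introduction}

This paper concerns the second eigenfunctions of the anisotropic problem
\begin{equation}\label{EL}
\begin{cases}
-\dv(\Phi_\xi(\nabla u))=\lambda|u|^{p-2}u&\text{in }\Omega\\
u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^2$ is a bounded convex domain, $1<p<\infty$, and $\Phi=\frac1pH^p$ for a norm $H$. The Euclidean norm gives the $p$-Laplacian.

Alberico, di Blasio and Feo \cite{AdBF} produced eigenfunctions for general anisotropic $N$-functions $\Phi$ by constrained minimization. In the homogeneous case \eqref{EL}, this procedure gives the first eigenfunction, which has constant sign. The next eigenvalue $\lambda_2$ also has a variational description, and for the $p$-Laplacian its eigenfunctions are known to have two nodal domains \cite{CFG1,CFG2}. Much less is known about the shape of these domains. Two questions are classical.

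The first is whether the nodal line must reach the boundary, as Payne \cite{P1} conjectured for the Laplacian. For $p=2$ this was proved by Payne \cite{P2} and Lin \cite{Lin} under symmetry assumptions, by Melas \cite{M} in smooth convex planar domains, and by Alessandrini \cite{A1} in all convex planar domains. It fails in some multiply connected domains \cite{HHN}. For $p\ne2$, the closest result known to us is that of Bobkov and Kolonitskii \cite{BK}, who use polarization in Steiner symmetric domains.

The second question is whether the nodal line in a disc is a diameter. For $p\neq2$ variables cannot be separated. Second eigenfunctions were shown to be nonradial by Parini \cite{Pa} for $p$ close to $1$, by Benedikt, Dr\'abek and Girg \cite{BDG} for all $p$ with computer assistance, and by Anoop, Dr\'abek and Sasi \cite{ADS} in balls of every dimension. The computations of \cite{Ho} support the expected answer, but the equality between $\lambda_2$ and the first eigenvalue of the half-disc was left open (see \cite{ABP}). Analogy with the Laplacian is not a safe guide here: Bobkov \cite{B} has recently shown that the $p$-Laplacian can have eigenvalues outside the Ljusternik--Schnirelman sequence.

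Our aim is to answer both questions in the affirmative, for every $p$ and for every second eigenfunction.

For the first question we deform the operator into the Laplacian, keeping it homogeneous and translation invariant. Second eigenfunctions may jump during the deformation, so we follow \emph{local} minimizers of the associated partition problem. We show that a local minimizer with a closed nodal line can be continued all the way to $p=2$, where it contradicts Melas' theorem. Several ideas come from the linear theory: the continuity method and the boundary identity \eqref{green} from Lin \cite{Lin}, and the use of the functions $u_{x_1}+tu$ from Payne \cite{P2} and Melas \cite{M}. At degenerate points we combine the Hartman--Wintner method \cite{HW} with the classical quasiregularity of planar gradients. The normalization of Taylor remainders in Proposition \ref{strict} is similar to that of Figalli and Zhang \cite{FZ}.

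For the second question we compare an eigenfunction with its odd reflection. Two comparison principles, one coming from homogeneity and one from rotations, force every nodal domain of the difference that reaches the circle to reach both coordinate axes. A planar argument and the Pohozaev identity then show that the difference vanishes.

Section \ref{sec2} introduces the deformation and develops the local and linearized theory. Section \ref{sec3} contains the statements and some examples, and Section \ref{sec4} the proofs.

\section{Functional setting}\label{sec2}

Throughout, $\Omega\subset\R^2$ is a bounded convex domain of class $C^\infty$, with outer normal $\nu$. The norm $H$ is \emph{smooth and strongly convex}, that is, $H\in C^\infty(\R^2\setminus\{0\})$ and the Hessian of $H^2$ is positive definite there. We write $v^\pm=\max\{\pm v,0\}$.

\subsection{A family of $N$-functions}

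Fix a smooth and strongly convex norm $N(s,\xi)$ on $\R\times\R^2$ with $N(0,\xi)=H(\xi)$. One may take $N=|s|f(\xi/|s|)$, where $f$ is obtained from $\sqrt{1+H^2}$ by mollifying near the origin and gluing with a cut-off function. For $\tau,\e\in[0,1]$ set
\[
p_\tau=(1-\tau)p+2\tau,\qquad P=\big((1-\tau)N^2+\tau|\cdot|^2\big)^{p_\tau/2},\qquad \sD v=(\e v,\nabla v).
\]
When no confusion can arise we write $p$ for $p_\tau$. The Hessian of $P$ at $U$ is comparable to $|U|^{p-2}$ times the identity. On $W^{1,p}_0(\Omega)$ define
\[
R(v)=\frac{\int_\Omega P(\sD v)\,dx}{\int_\Omega|v|^p\,dx},\qquad I(v)=\int_\Omega \big(P(\sD v)-\lambda|v|^p\big)\,dx .
\]
A \emph{solution} is a nonzero critical point of $I$ for some $\lambda$, namely a nonzero weak solution of
\begin{equation}\label{eq}
-\dv P_\xi(\sD u)+\e P_s(\sD u)=p\lambda|u|^{p-2}u .
\end{equation}
For $\tau=\e=0$ this is \eqref{EL}. For $\tau=1$ it is $-\Delta u=(\lambda-\e^2)u$. When $\e>0$, the equation degenerates only where $u$ and $\nabla u$ both vanish.

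Solutions are bounded, by Moser iteration, and nonnegative solutions are positive, by Harnack's inequality. If a solution $u$ changes sign, then $R(u^\pm)=\lambda$.

\begin{lemma}\label{compact}
Let $u$ be a solution with $\max|u|=1$. The following hold with constants independent of $\tau$ and $\e$.
\begin{itemize}
\item[(a)] If $\lambda\le\lambda_0$, then $\|u\|_{C^{1,\alpha}(\overline\Omega)}\le C(\lambda_0)$ for some $\alpha>0$.
\item[(b)] $|\nabla u|\le C\lambda^{1/p}$. If $u$ changes sign, then $\max u^\pm\ge c>0$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $U(z,x)=e^{\e z}u(x)$ solves
\[
\dv \nabla P(\nabla U)=p\,\e P_s(\nabla U)-p\lambda|U|^{p-2}U\qquad\text{in }\R\times\Omega .
\]
Bounded solutions of equations with this $p$-Laplacian structure satisfy $C^{1,\alpha}$ estimates in the interior, and near smooth boundary portions on which they vanish \cite{Li}. This gives (a). Applied after a dilation by $\lambda^{1/p}$, it also gives the gradient bound.

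Suppose that $\max u_j^-\to0$ along a sequence of sign-changing solutions. If $\lambda_j$ is bounded, a subsequence converges to a positive solution. Then $|\{u_j<0\}|\to0$, which is incompatible with $R(u_j^-)=\lambda_j$. If $\lambda_j\to\infty$, dilate by $\lambda_j^{1/p}$ about a maximum point. In the limit we get a positive solution $V$ of $-\dv P_\xi(0,\nabla V)=pV^{p-1}$ in a plane or a half-plane. Testing with $\eta^p/V^{p-1}$ gives $\int\eta^p\le\int P(0,\nabla\eta)$ for every test function $\eta\ge0$, which is false by scaling. The case of $u^+$ is symmetric.
\end{proof}

By Schauder theory, a solution is of class $C^2$ near every point of $\overline\Omega$ at which $\sD u\neq0$.

\subsection{Singular points}

For a solution $u$, let $S=\{x\in\overline\Omega: u(x)=|\nabla u(x)|=0\}$.

\begin{lemma}\label{singular}
The set $S$ is finite. Each $x_0\in S$ is an isolated critical point of $u$, and has an order $k\geq1$ with the following properties.
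\begin{itemize}
\item[(a)] $|u(x)|\le C|x-x_0||\nabla u(x)|$ near $x_0$.
\item[(b)] Near $x_0$, the nodal set divides $\Omega$ into sectors of alternating sign. There are $2k+2$ of them if $x_0\in\Omega$, and $k+1$ if $x_0\in\partial\Omega$.
\item[(c)] Let $x_0=0\in\partial\Omega$, $\Omega\subset\{x_2>0\}$ and $k=2$, and let $u_\nu<0$ at the other boundary points near $0$. Then there are disjoint arcs $c_+,c_-\subset\Omega$ issuing from $0$, with $c_+$ to the right of $c_-$, such that $\pm u_{x_1}\ge\frac12|\nabla u|$ on $c_\pm$.
\end{itemize}
Moreover, if $\e=0$, then $P_\xi(\sD u)\in W^{1,2}_{\rm loc}(\Omega)$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{A Beltrami inequality.} Put $\gamma=p-1$ if $\e=0$, and $\gamma=1$ if $\e>0$. On $\{\nabla u\ne0\}$, equation \eqref{eq} gives
\begin{equation}\label{nondiv}
|a_{ij}u_{x_ix_j}|\le C\big(|\nabla u|+|u|^\gamma|\nabla u|^{1-\gamma}\big)
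\end{equation}
with bounded, uniformly elliptic coefficients. Near a boundary point we flatten the boundary by a diffeomorphism tangent to the identity, and extend $u$ as an odd function. This preserves \eqref{nondiv}, so we may work in a disc.

Let $F=|\nabla u|^{\gamma-1}(u_{x_1}-iu_{x_2})$. It is continuous, and locally Lipschitz where it is not zero. In the plane, \eqref{nondiv} bounds $|\nabla^2u|^2$ by $-C\det\nabla^2u$ plus a multiple of the square of the right-hand side. Hence, on $\{F\neq0\}$,
\begin{equation}\label{qr}
|\nabla F|^2\le C\det\nabla F+C(|F|+|u|^\gamma)^2 .
\end{equation}
The form $\mathbf 1_{\{|F|>\delta\}}\,dF_1\wedge dF_2$ is the differential of $\frac12(1-\delta^2/|F|^2)^+(F_1dF_2-F_2dF_1)$. Multiplying \eqref{qr} by $\eta^2\mathbf 1_{\{|F|>\delta\}}$, with $\eta$ a cut-off function, and integrating by parts, we bound $\int_{\{|F|>\delta\}}\eta^2|\nabla F|^2$ independently of $\delta$. Thus $F\in W^{1,2}_{\rm loc}$, which proves the last assertion of the lemma.

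Now let $x_0=0\in S$ and $z=x_1+ix_2$. By \eqref{qr}, $F_{\bar z}=\mu F_z+h$, with $\|\mu\|_\infty<1$ and $|h|\le C(|F|+|u|^\gamma)$. Extend $\mu$ by zero, and let $\chi$ be a quasiconformal homeomorphism of $\mathbb C$ with $\chi_{\bar z}=\mu\chi_z$ and $\chi(0)=0$. Then $\nabla\chi^{-1}\in L^s_{\rm loc}$ for some $s>2$ \cite{AIM}. Set
\[
f=F\circ\chi^{-1},\qquad M(\rho)=\max_{|\zeta|\le\rho}|f(\zeta)| .
\]
The preimages of discs under $\chi$ are quasidiscs with a uniform constant. Any two points of such a set are joined within it by a curve of length comparable to their distance \cite{GH}. Therefore
\begin{equation}\label{ubound}
|u(z)|\le C|z|M(|\chi(z)|)^{1/\gamma},
\end{equation}
and consequently, near $0$,
\begin{equation}\label{dbar}
|f_{\bar\zeta}|\le\omega(\zeta)M(|\zeta|)\qquad\text{for some }\omega\in L^s .
\end{equation}

\step2 \emph{Either $f=0$ near $0$, or $f=\zeta^k(c+o(1))$ with $c\neq0$ and $k\ge1$.} Let $\beta=1-2/s$. If $f=O(|\zeta|^j)$, then $g=f/\zeta^j$ is bounded and $g_{\bar\zeta}\in L^s$, so $g$ is continuous. Suppose that $g(0)=0$, and that $g=O(|\zeta|^a)$ for some $0\le a<1$ with $a+\beta\ne1$. By \eqref{dbar}, the Cauchy--Pompeiu formula and H\"older's inequality,
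\[
|g(\zeta)|\le C|\zeta|+C|\zeta|\int\frac{\omega(w)|w|^{a-1}}{|w-\zeta|}\,dw\le C|\zeta|^{\min\{1,a+\beta\}} .
\]
After finitely many repetitions we obtain $f=O(|\zeta|^{j+1})$. Hence either $f$ has the stated form, or $f=O(|\zeta|^j)$ for all $j$.

In the latter case let $A_j=\sup_{|\zeta|\le\rho}|f|/|\zeta|^j$. Then $|(f/\zeta^j)_{\bar\zeta}|\le A_j\omega$. Subtracting the Cauchy transform and using the maximum principle, we get
\[
A_j\le\rho^{-j}M(\rho)+C\rho^\beta A_j,
\]
with $C$ independent of $j$. Fix $\rho$ with $C\rho^\beta\le\frac12$ and let $j\to\infty$. It follows that $f=0$ for $|\zeta|<\rho$.

\step3 \emph{Conclusion.} By Step 2, the set of points of $\overline\Omega$ near which $u$ vanishes identically is open and closed, hence empty. So $F=\chi^k(c+o(1))$ at each point of $S$, and $S$ is finite. Property (a) follows from \eqref{ubound}.

The vector field $\nabla u$ has index $-k$ at $x_0$. At an isolated critical point of a $C^1$ function with index $-k<0$, the level set consists of $k+1$ curves crossing only at that point \cite[Lemma 3.1]{AM}. This gives (b); at a boundary point, one of these curves is the boundary.

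In case (c), $\arg F=-\pi/2$ on the flattened boundary. By odd symmetry, $\arg F$ increases by $2\pi$ as one goes counterclockwise from the right half-axis to the left one. Take for $c_+$ and $c_-$ the preimages under $\chi$ of the two rays along which $\arg F$ tends to $0$ and to $\pi$, respectively.
\end{proof}

\subsection{The second variation}

Let $u$ be a sign-changing solution, and set
\[
\cR=\{x\in\overline\Omega:\sD u\ne0\},\qquad Z=\overline\Omega\setminus(\cR\cup S).
\]
The set $Z$ is empty if $\e>0$, and is a compact subset of $\{u\neq0\}$ if $\e=0$. Let $\cT$ be the space of Lipschitz functions that vanish on $\partial\Omega$ and near $S$, and that agree with a constant multiple of $u$ near each point of $Z$. Define
\[
Q(\psi,\zeta)=\int_{\cR}\nabla^2P(\sD u)\,\sD\psi\cdot\sD\zeta\,dx-p(p-1)\lambda\int_\Omega|u|^{p-2}\psi\zeta\,dx,\qquad Q(\psi)=Q(\psi,\psi).
\]
Away from $S$ the zeros of $u$ are simple, so $|u|^{p-2}$ is locally in $L^s$ there, for some $s>1$. By dominated convergence, and by homogeneity near $Z$,
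\[
I(u+\eta\psi)=\tfrac12\eta^2Q(\psi)+o(\eta^2),
\]
uniformly for $\psi$ in bounded subsets of finite-dimensional subspaces of $\cT$. We say that $u$ has \emph{index one} if $Q$ is negative definite on no two-dimensional subspace of $\cT$.

A \emph{Jacobi field} is a function $J\in W^{1,2}_{\rm loc}(\Omega\cap\cR)$ with $Q(J,\zeta)=0$ for all $\zeta\in C_c^\infty(\Omega\cap\cR)$. Examples are $u$ and its derivatives $u_e=e\cdot\nabla u$. We shall use the following theorem \cite{A2}.

\medskip\noindent
(UC) \emph{Consider a linear equation in divergence form in a connected planar open set. Assume that the leading coefficients are locally bounded and locally uniformly elliptic, that the first-order coefficients are locally bounded, and that the zero-order coefficient is in $L^s_{\rm loc}$ with $s>1$. Then a solution that vanishes on an open set vanishes identically.}

\medskip\noindent
By extension by zero, the same conclusion holds for a solution with zero Cauchy data on a boundary arc near which these assumptions remain valid.

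Call a function $\psi$ \emph{null} if there are $\psi_j\in\cT$ with $Q(\psi_j)\to0$ that vanish wherever $\psi$ does, and that agree with $\psi$ on each compact subset of $\cR$ for large $j$.

\begin{lemma}\label{null}
Let $J=u_e+tu$, with $e\in\R^2$ and $t\in\R$. Let $G$ be a component of $\{x\in\Omega:J\ne0\}$ such that $J=0$ on $\partial G\cap\partial\Omega$. Then $J\mathbf 1_G$ is null.
\end{lemma}

\begin{proof}
Let $\eta$ vanish within distance $\rho$ of $S$ and equal $1$ beyond distance $2\rho$, with $|\nabla\eta|\le C/\rho$. If $Z=\emptyset$, then $\eta J\mathbf 1_G\in\cT$. Testing the equation for $J$ with $\eta^2J\mathbf 1_G$ gives
\begin{equation}\label{cut}
Q(\eta J\mathbf 1_G)=\int_GJ^2\,P_{\xi\xi}(\sD u)\nabla\eta\cdot\nabla\eta\,dx .
\end{equation}
Since $|J|\le C|\nabla u|$ near $S$ and $\nabla u=0$ on $S$, this tends to $0$ with $\rho$.

Let $Z\ne\emptyset$, so that $\e=0$. Since $P_\xi(\sD u)\in W^{1,2}_{\rm loc}$, we may differentiate \eqref{eq} across $Z$. Thus $Q(J,\zeta)=0$ for all $\zeta\in\cT$. Testing the equation for $u_{x_i}$ with $(\pm u_{x_i}-\delta)^+$ times the square of a cut-off function shows that $|\nabla u|^{p-2}|\nabla^2u|^2$ is integrable over $\cR$ near $Z$.

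Let $\beta_\delta$ be a Lipschitz function of $|\nabla u|/\delta$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and put $\psi_\delta=\eta(\beta_\delta u_e+tu)\mathbf 1_G$. For small $\delta$ we have $\psi_\delta\in\cT$: if $t=0$ it vanishes near $Z$, and if $t\neq0$ then $\mathbf 1_G$ is locally constant near $Z$. The integrability just proved gives
\[
\int_\cR|\nabla u|^{p-2}|\nabla(\psi_\delta-\eta J\mathbf 1_G)|^2\,dx\to0\qquad\text{as }\delta\to0 .
\]
Letting $\delta\to0$ in $Q(J,\eta\psi_\delta)=0$, we obtain \eqref{cut} again. A diagonal sequence completes the proof.
\end{proof}

\begin{lemma}\label{pieces}
Let $u$ have index one. There is $\psi_0\in\cT$ with $Q(\psi_0)<0$, and $Q(\psi)\geq0$ whenever $\psi\in\cT$ and $Q(\psi,\psi_0)=0$. Moreover:
\begin{itemize}
\item[(a)] a null function whose support does not meet that of $\psi_0$ is a Jacobi field;
\item[(b)] if $\psi^1,\psi^2$ are null and $\psi^1\psi^2=0$, then $c_1\psi^1+c_2\psi^2$ is a Jacobi field for some $(c_1,c_2)\neq0$.
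\end{itemize}
\end{lemma}

\begin{proof}
If $Q\ge0$ on $\cT$, the Cauchy--Schwarz inequality shows that every null function is a Jacobi field. But $u\mathbf 1_G$ is null for each nodal domain $G$, and its conormal derivative jumps across the nodal set. Hence $\psi_0$ exists, and $Q\geq0$ on its $Q$-orthogonal complement because the index is one.

If $\psi_j$ lies in this complement and $Q(\psi_j)\to0$, then $Q(\psi_j,\zeta)\to0$ for all $\zeta\in\cT$, again by Cauchy--Schwarz. This proves (a). For (b), choose unit vectors $(c_{1,j},c_{2,j})$ such that $c_{1,j}\psi_j^1+c_{2,j}\psi^2_j$ is orthogonal to $\psi_0$, and pass to a subsequence.
\end{proof}

\section{Main results}\label{sec3}

Let $\cN=\{w\in W^{1,p}_0(\Omega):\|w^+\|_1=\|w^-\|_1=1\}$, with the $L^1$ distance. For a sign-changing function $v$, set
\[
\hat v=\frac{v^+}{\|v^+\|_1}-\frac{v^-}{\|v^-\|_1}\in\cN,\qquad \Lambda(v)=\max\{R(v^+),R(v^-)\}.
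\]

\begin{definition}
The \emph{second eigenvalue} of \eqref{EL} is $\lambda_2=\min_\cN\Lambda$, computed for $\tau=\e=0$. A \emph{second eigenfunction} is a nonzero weak solution of \eqref{EL} with $\lambda=\lambda_2$.
\end{definition}

This is the usual notion. The first eigenvalue $\lambda_1$ of a domain is simple, and it is the only one with a positive eigenfunction (see \cite{Lq} for the Euclidean case). So, by Proposition \ref{locmin} below, $\lambda_2$ is the least eigenvalue above $\lambda_1$.

\begin{theorem}\label{payne}
Let $\Omega\subset\R^2$ be a bounded convex domain of class $C^\infty$, let $1<p<\infty$, and let $H$ be a smooth and strongly convex norm. The nodal set of every second eigenfunction $u$ of \eqref{EL} is a simple arc joining two distinct points of $\partial\Omega$. The gradient of $u$ vanishes at these two points, and nowhere else on the arc or on $\partial\Omega$.
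\end{theorem}

\begin{theorem}\label{disc}
Let $1<p<\infty$, let $\D$ be the unit disc, and let $\D^+$ be a half-disc. For the $p$-Laplacian,
\[
\lambda_2(\D)=\lambda_1(\D^+).
\]
Up to a rotation and a constant factor, every second eigenfunction in $\D$ is the odd extension of the first eigenfunction of $\D^+$. In particular, its nodal line is a diameter.
\end{theorem}

\begin{remark}
It is shown in \cite{ABP} that the Ljusternik--Schnirelman eigenvalues of the disc satisfy $\lambda_2\le\lambda_3\le\lambda_1(\D^+)$. Theorem \ref{disc} therefore gives $\lambda_2=\lambda_3$ for every $p$.
\end{remark}

\begin{remark}
The proofs use planar topology and the homogeneity of $\Phi$. We make no claim about higher dimensions, nonsmooth domains, or the nonhomogeneous $N$-functions of \cite{AdBF}.
\end{remark}

Theorem \ref{payne} rests on three propositions about equation \eqref{eq}. In the first two, $\tau,\e\in[0,1]$ are arbitrary.

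\begin{proposition}\label{locmin}
If $w$ is a local minimizer of $\Lambda$ in $\cN$, then $w=\hat u$ for some solution $u$. Every solution $u$ with $\hat u=w$ has index one.
\end{proposition}

\begin{proposition}\label{types}
A sign-changing solution of index one has exactly two nodal domains, and is of one of the following types.
\begin{itemize}
\item[\rm(I)] $S=\emptyset$. In particular, $u_\nu$ does not vanish on $\partial\Omega$.
\item[\rm(II)] $S$ consists of two boundary points at which $u_\nu$ changes sign, and the nodal set is a simple arc joining them.
\end{itemize}
\end{proposition}

\begin{proposition}\label{strict}
Let $\e>0$, and let $u$ be a solution of index one and type {\rm(I)}. Then $\hat u$ is a strict local minimizer of $\Lambda$ in $\cN$.
\end{proposition}

\subsection{Examples}

\noindent\textbf{Example 1.} For $\Phi(\xi)=\frac1p|\xi|^p$, Theorem \ref{payne} extends Melas' theorem to the $p$-Laplacian for all $p\in(1,\infty)$.

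\medskip\noindent\textbf{Example 2.} Let $A_1,\dots,A_K$ be positive definite symmetric matrices, and let $q>1$. Theorem \ref{payne} applies to
\[
\Phi(\xi)=\frac1p\Big(\sum_{k=1}^K(A_k\xi\cdot\xi)^{q/2}\Big)^{p/q}.
\]
In general this operator is nonlinear even when $p=2$, and it has no axis of symmetry.

\medskip\noindent\textbf{Example 3.} Let $\Phi(\xi)=\frac1p(A\xi\cdot\xi)^{p/2}$ and $\Omega=\{A^{-1}x\cdot x<1\}$. By Theorem \ref{disc} and a linear change of variables, the nodal lines of second eigenfunctions are exactly the chords through the centre.

\section{Proofs of main results}\label{sec4}

\begin{proof}[Proof of Proposition \ref{locmin}]
Let $\lambda=\Lambda(w)$ and $w_s=(1+s)w^+-(1-s)w^-$ for $s\in[-1,1]$. Then $I(w_s)\le0$.

\step1 \emph{There is no continuous path $\zeta_s$ in $W^{1,p}_0(\Omega)$ such that, for all small $\eta>0$, the functions $v_s=w_s+\eta\zeta_s$ satisfy}
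\[
I(v_s)<0\ \text{ for all }s,\qquad I(v_s)\le-c\eta\ \text{ for }|s|\ge\tfrac12 .
\]
Suppose there is. We have $I(v)=I(v^+)+I(v^-)$ and $I(v^\pm)\ge-\lambda\|v^\pm\|_p^p$. Since $\|v_1^-\|_p\le C\eta$, it follows that $I(v_1^+)<I(v_1^-)$. The opposite inequality holds at $s=-1$. Hence $I(v_s^+)=I(v_s^-)<0$ for some $s$, and then $\Lambda(\hat v_s)<\lambda$. If $|s|\ge\frac12$, then $\|v_s^\pm\|_p^p\ge c'\eta$. So in all cases $1\pm s\ge c''\eta^{1/p}\gg\eta$. Thus $\hat v_s\to w$ as $\eta\to0$, contrary to local minimality.

\step2 \emph{Some $w_s$ is a solution.} Otherwise, a partition of unity gives a path with $I'(w_s)\zeta_s\le-1$, contrary to Step 1. The functions $w_{\pm1}$ are not solutions, since they have one sign and vanish on a set of positive measure. So $|s|<1$ and $\hat w_s=w$.

\step3 \emph{The index is one.} Step 1 remains valid with $u_s=(1+s)u^+-(1-s)u^-$ in place of $w_s$. Let $\ell=I'(u^+)$. Since $I'(u)=0$,
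\[
I'(u_s)=\big((1+s)^{p-1}-(1-s)^{p-1}\big)\,\ell .
\]
Choose $\psi\in\cT$ with $\ell(\psi)=-1$, supported near a nodal point outside $S$. If the index were not one, there would be $\phi\in\cT$ with $\ell(\phi)=0$ and $Q(\phi)<0$. Take $\zeta_s=\phi+s\psi$. Then $I'(u_s)\zeta_s\le-cs^2$.

By homogeneity, the second variation at $u_s$ is obtained by multiplying the integrand of $Q$ by $(1\pm s)^{p-2}$ on $\{\pm u>0\}$. Hence there is $s_0\in(0,\frac12)$ such that $I(u_s+\eta\zeta_s)\le-c\eta^2$ for $|s|\le s_0$ and small $\eta$. For $|s|\ge s_0$, the first-order term gives $I(u_s+\eta\zeta_s)\le-c\eta$. This contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Proposition \ref{types}]
\textbf{Step 1.} \emph{Reduction to a boundary point of order two.} Suppose there are at least three nodal domains $G_1,G_2,G_3$. By Lemmas \ref{null} and \ref{pieces}, a nontrivial combination $c_1u\mathbf 1_{G_1}+c_2u\mathbf 1_{G_2}$ is a Jacobi field. Its conormal derivative is continuous, so it is the same multiple of $u$ on the two sides of each nodal arc. As $\Omega\setminus S$ is connected, this multiple is the same everywhere. It is zero on $G_3$, a contradiction.

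Thus there are two nodal domains. By the Jordan curve theorem, they cannot alternate four times around a point, or along $\partial\Omega$. Lemma \ref{singular}(b) now shows that $S\subset\partial\Omega$, and that the sum of the orders of the points of $S$ is $0$ or $2$. If $S$ is empty, $u$ is of type (I). If $S$ consists of two points of order one, the nodal set contains an arc joining them. It contains nothing else, as there are only two nodal domains, and $u$ is of type (II).

It remains to exclude that $S$ is a single point of order two. We may assume that this point is $0$, that $\Omega\subset\{x_2>0\}$, and that $u_\nu<0$ on $\partial\Omega\setminus\{0\}$.

\step2 \emph{The functions $J_t=u_{x_1}+tu$.} By convexity, the sets $\Gamma_\pm=\{x\in\partial\Omega:\pm\nu_1<0\}$ are arcs. We have $\pm J_t>0$ on $\Gamma_\pm$, and $J_t=0$ on the rest of $\partial\Omega$. By Lemma \ref{singular}(a) and (c), $\pm J_t>0$ on $c_\pm$ near $0$, locally uniformly in $t$. Let $G_t^\pm$ be the component of $\{x\in\Omega:\pm J_t>0\}$ that contains this part of $c_\pm$, and let
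\[
O_\pm=\{t\in\R:\ \overline{G_t^\pm}\cap\Gamma_\pm\neq\emptyset\}.
\]
These sets are open. The cyclic order of $c_-,c_+,\Gamma_-,\Gamma_+$ is the one just written, so a path from $c_+$ to $\Gamma_+$ must cross a path from $c_-$ to $\Gamma_-$. Hence $O_+\cap O_-=\emptyset$.

If $t\notin O_\pm$, then $J_t\mathbf 1_{G_t^\pm}$ is null by Lemma \ref{null}. It vanishes in a neighbourhood of $\Gamma_+\cup\Gamma_-$, but not on $c_\pm$. A thin collar of $\partial\Omega$ in $\Omega$ is connected and lies in $\cR$. Therefore (UC) shows that
\begin{equation}\label{nojac}
\text{no nontrivial combination of such null functions is a Jacobi field.}
\end{equation}

\step3 \emph{Both $O_+$ and $O_-$ are nonempty.} Choose a disc $B_r$ centred at $0$ whose closure does not meet the support of $\psi_0$. As $t\to+\infty$, $J_t/t\to u$ uniformly. For small $\delta$ the convergence is in $C^1$ on $\{|u|\le\delta\}\setminus B_{r/2}$, where $|\nabla u|\geq c>0$. So, for large $t$, every point of $\{J_t>0\}\setminus B_r$ can be joined within $\{J_t>0\}$ to $\{u\ge\delta\}$, by following $\nabla u$.

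The compact set $\{u\ge\delta\}$ lies in a compact connected subset of $\{u>0\}\cup\Gamma_+$ that meets $\Gamma_+$. On this subset $J_t>0$ for large $t$. Hence, if $t$ is large and $t\notin O_+$, then $G_t^+\subset B_r$. By Lemma \ref{pieces}(a) this contradicts \eqref{nojac}. Thus $O_+\neq\emptyset$. The same argument with $t\to-\infty$ gives $O_-\neq\emptyset$.

Since $\R$ is connected, some $t$ belongs to neither set. Now Lemma \ref{pieces}(b) contradicts \eqref{nojac}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{strict}]
Here $\cR=\overline\Omega$. All zeros of $u$ in $\overline\Omega$ are simple, so integration along transversal segments gives
\begin{equation}\label{trace}
\int_\Omega|u|^{-a}|f|\,dx\le C_a\|f\|_{W^{1,1}(\Omega)}\qquad\text{for }0\le a<1 .
\end{equation}
The form $Q$ is continuous on $W^{1,2}_0(\Omega)$. It is nonnegative on the kernel of $\ell_0=Q(\psi_0,\cdot)$, and an element of that kernel with $Q=0$ is a Jacobi field. Let $X$ be the space of Jacobi fields in $W^{1,2}_0(\Omega)$.

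\step1 \emph{$X$ is spanned by $u$.} Let $v\in X\setminus\{0\}$. It is continuous in $\Omega$, and of class $C^1$ up to the boundary. For $p<2$ the latter follows from Hardy's inequality, which puts $|u|^{p-2}v$ first in $L^2$, and then in every $L^s$, near $\partial\Omega$. By (UC), $v_\nu$ vanishes identically on no boundary arc.

The function $v$ has at most two nodal domains. Otherwise a nontrivial combination of its restrictions to two of them would lie in $\ker\ell_0$ and have $Q=0$. It would then be a Jacobi field vanishing on an open set, contrary to (UC). By the Jordan curve theorem, $v_\nu$ cannot take alternating signs at four points of $\partial\Omega$.

Green's formula for the Jacobi fields $v$ and $u_e$ reads
\begin{equation}\label{green}
\int_{\partial\Omega}\omega\,v_\nu\,(e\cdot\nu)\,d\mathcal H^1=0\qquad\text{for }e\in\R^2,
\end{equation}
where $\omega=|u_\nu|\,P_{\xi\xi}(\sD u)\nu\cdot\nu>0$. If $\dim X\ge2$, we can choose $v\neq0$ that also satisfies $\int_{\partial\Omega}\omega v_\nu=0$. Then two points $y_1,y_2$ divide $\partial\Omega$ into an arc where $v_\nu\ge0$ and an arc where $v_\nu\le0$.

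By convexity, there is a function $a+e\cdot\nu$, not identically zero, such that $(a+e\cdot\nu)v_\nu\ge0$ on $\partial\Omega$. If $\nu(y_1)\neq\nu(y_2)$, use an affine function vanishing at these two normals. If they are equal, one of the arcs is a segment, and we use $\pm(1-\nu(y_1)\cdot\nu)$. The integral of $\omega(a+e\cdot\nu)v_\nu$ is zero, so $v_\nu$ vanishes on an arc. This contradiction proves Step 1.

\step2 \emph{Strict minimality.} Suppose that $w_j\in\cN\setminus\{\hat u\}$, $w_j\to\hat u$ and $\Lambda(w_j)\le\lambda$. Then $w_j^\pm\rightharpoonup\hat u^\pm$ in $W^{1,p}_0(\Omega)$. Let $\ell_1(\psi)=\int_\Omega u\psi$. By \eqref{trace}, both $\ell_0$ and $\ell_1$ are continuous on $W_0^{1,1}(\Omega)$. Also $\ell_0(u)=0$ and $\ell_1(u)\ne0$, while $\ell_0(u^+)\neq0$ because $Q(u^+)=0$ and $u^+\notin X$. Solving a $2\times2$ linear system, we find $a_j,b_j>0$ such that $\phi_j=a_jw_j^+-b_jw_j^--u$ satisfies
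\[
\ell_0(\phi_j)=\ell_1(\phi_j)=0,\qquad \phi_j\neq0,\qquad\phi_j\to0\text{ in }L^p,\qquad I(u+\phi_j)\le0 .
\]
Let $A_j$ and $B_j$ be the first-order Taylor remainders of $P(\sD u+\sD\phi_j)$ and of $|u+\phi_j|^p$. Since $I(u)=0$ and $I'(u)=0$,
\begin{equation}\label{AB}
\int_\Omega A_j\,dx\le\lambda\int_\Omega B_j\,dx .
\end{equation}
Put $\varphi(t)=(1+t)^{p-2}t^2$ and $a=(2-p)^+$. Then $A_j$ is comparable to $\varphi(|\sD\phi_j|)$, and $0\le B_j\le C|u|^{-a}\varphi(|\phi_j|)$. Let $t_j^2=\int_\Omega\varphi(|\sD\phi_j|)\,dx$. By \eqref{AB}, $t_j\to0$. The functions $\phi_j/t_j$ are bounded in $W^{1,\min\{p,2\}}_0(\Omega)$, so a subsequence converges weakly and a.e.\ to some $\psi$.

The functions $f_j=\varphi(|\phi_j|)/t_j^2$ are bounded in $W^{1,1}$, hence in $L^2$. Choose $\sigma>1$ with $\sigma a<1$. By \eqref{trace} and H\"older's inequality, $|u|^{-a}f_j$ is bounded in $L^{2\sigma/(\sigma+1)}$. Vitali's theorem gives
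\[
t_j^{-2}\int_\Omega B_j\,dx\to\frac{p(p-1)}2\int_\Omega|u|^{p-2}\psi^2\,dx .
\]
By \eqref{AB} this limit is positive, so $\psi\ne0$.

On the sets $E_j=\{|\sD\phi_j|\le t_j^{1/2}\}$ we have $A_j=(\frac12+o(1))\nabla^2P(\sD u)\sD\phi_j\cdot\sD\phi_j$. Moreover $|\Omega\setminus E_j|\to0$, so that $\mathbf 1_{E_j}\sD\phi_j/t_j\rightharpoonup\sD\psi$ in $L^2$. Lower semicontinuity and \eqref{AB} show that $\psi\in W^{1,2}_0(\Omega)$ and $Q(\psi)\le0$. As $\ell_0(\psi)=0$, we get $\psi\in X$. Step 1 and $\ell_1(\psi)=0$ then give $\psi=0$, a contradiction.
\end{proof}

The next lemma allows local minimizers to be continued. A subscript $j$ refers to the parameters $(\tau_j,\e_j)$.

\begin{lemma}\label{persist}
Let $\cK\subset\cN$ be a nonempty compact set of Lipschitz functions. Suppose that $\Lambda=\lambda$ on $\cK$, and that $\Lambda>\lambda$ elsewhere in the closed $\delta$-neighbourhood of $\cK$. Let $(\tau_j,\e_j)\to(\tau,\e)$. Then, for large $j$, there are solutions $u_j$ of index one with $\lambda_j\le\inf_\cK\Lambda_j$. A subsequence converges in $C^1(\overline\Omega)$ to a solution $u$ with $\hat u\in\cK$.
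\end{lemma}

\begin{proof}
By the direct method, $\Lambda_j$ has a minimizer $w_j$ in the closed $\delta$-neighbourhood. Comparison with an element of $\cK$ gives $\limsup\Lambda_j(w_j)\le\lambda$. A subsequence converges weakly in $W^{1,r}_0$ for all $r<p$, and strongly in $L^q$ for some $q>p$. By lower semicontinuity, its limit belongs to $\cN$ and has $\Lambda\le\lambda$, so it lies in $\cK$. It follows that $w_j$ is a local minimizer for large $j$. Proposition \ref{locmin} and Lemma \ref{compact} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{payne}]
By Propositions \ref{locmin} and \ref{types}, each second eigenfunction is of type (I) or (II). Suppose that one is of type (I).

\step1 \emph{Passage to $\e>0$.} By Proposition \ref{locmin} and Lemma \ref{compact}, the minimizers of $\Lambda$ in $\cN$ form a compact set. They are the functions $\hat u$, with $u$ a second eigenfunction. Both types are open conditions in $C^1(\overline\Omega)$, so the minimizers of type (I) form a compact set $\cK$ at positive distance from the others. Apply Lemma \ref{persist} with $\tau_j=0$ and $\e_j\downarrow0$. We obtain a solution of index one and type (I) for $\tau=0$ and some $\e>0$. Fix this $\e$, and call the eigenvalue $\lambda_0$.

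\step2 \emph{A bound on the growth of $\lambda$.} Let $u$ be a sign-changing solution at the parameter $\tau$, with $\max|u|=1$. By Lemma \ref{compact}, $|\sD u|\le C\lambda^{1/p}$ and $\int_\Omega(u^\pm)^p\ge c\lambda^{-2/p}$. Keep $u$ fixed, and differentiate $R(u^\pm)$ with respect to the parameter. We have $|\partial_\tau P|\le CP(1+|\log|\sD u||)$, and $t^p|\log t|\le t^p\log M+C/M$ for $0\le t\le M$ and $M\geq2$. With $M=C(2+\lambda)^2$, we get
\begin{equation}\label{gronwall}
|\partial_\tau\log R(u^\pm)|\le K\log(2+\lambda),
\end{equation}
where $K$ is independent of $u$ and $\tau$.

\step3 \emph{Continuation.} Let $T$ be the set of $\tau\in[0,1]$ for which there is a solution of index one and type (I) with
\[
\log(2+\lambda)\le e^{(K+1)\tau}\log(2+\lambda_0).
\]
Then $0\in T$, and we claim that $T$ is closed. By Lemma \ref{compact}, such solutions $u_j$, once normalized, subconverge in $C^1$ to a sign-changing solution $u$. Since $\e>0$, each test function for $u$ is a test function for $u_j$ when $j$ is large, and $Q_j\to Q$ on these functions. So $u$ has index one. As $u_\nu$ does not change sign, $u$ is of type (I) by Proposition \ref{types}.

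Let $\tau=\max T$, and let $u$ be a corresponding solution. If $\tau<1$, Proposition \ref{strict} allows us to apply Lemma \ref{persist} with $\cK=\{\hat u\}$ and $\tau_j\downarrow\tau$. Along a subsequence the resulting solutions are of type (I), and \eqref{gronwall} shows that $\tau_j\in T$. This is impossible, so $1\in T$.

At $\tau=1$, a sign-changing solution of index one is a second Dirichlet eigenfunction of the Laplacian. By Melas' theorem \cite{M}, in a smooth bounded convex planar domain its nodal line meets the boundary. So it is not of type (I). This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{disc}]
Here $\tau=\e=0$ and $P=|\xi|^p$. We use polar coordinates $(r,\theta)$. Testing $\Lambda$ with an odd extension gives $\lambda_2\le\lambda_1(\D^+)$.

\step1 \emph{Symmetrization.} Let $u$ be a second eigenfunction. Let $u^*$ be its rearrangement on each circle that is even in $\theta$ and nonincreasing on $[0,\pi]$. This preserves the $L^p$ norms of $u^\pm$ and does not increase those of their gradients \cite{SW}. By Proposition \ref{locmin}, there is a second eigenfunction $v=a(u^*)^+-b(u^*)^-$ with $a,b>0$. Define
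\[
\tilde v(x_1,x_2)=-v(-x_1,x_2),\qquad d=v-\tilde v .
\]
The function $\tilde v$ is also a second eigenfunction, even in $\theta$ and nonincreasing on $[0,\pi]$. The difference $d$ is even in both variables, and $v+\tilde v\ge0$ for $x_1\ge0$.

By Theorem \ref{payne} and Lemma \ref{singular}, $v_\nu$ changes sign, and $\nabla v\ne0$ in a thin open annulus $\mathcal A$ adjacent to $\partial\D$. The function $-v_\theta$ is a nonnegative Jacobi field in the upper half of $\mathcal A$, and is not identically zero there. By Harnack's inequality, $v_\theta<0$ and $\tilde v_\theta<0$ in that set.

In Steps 2--4 we show that the nodal line of $v$ is a diameter. Assume it is not. Then no nodal domain of $v$ or $\tilde v$ lies in a half-disc. Indeed, since $\lambda_2\le\lambda_1(\D^+)$, the restriction to such a domain would be a first eigenfunction of the half-disc, and so would not vanish inside it.

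Let $\D_{++}=\D\cap\{x_1>0,\,x_2>0\}$, and let $W$ be a component of $\{d\ne0\}\cap\D_{++}$ that meets $\mathcal A$. Steps 2 and 3 are symmetric in $v$ and $\tilde v$, so in them we assume $d>0$ in $W$.

\step2 \emph{$d$ is not identically zero on $\overline W\cap\{x_1=0\}$.} Suppose it is. Let $W'$ be the component of $\{d>0\}$ in the right half-disc that contains $W$. Then $d=0$ on $\partial W'$, and hence $\tilde v=v\ge0$ there. The connected set $\{\tilde v<0\}$ does not meet $\partial W'$ and is not contained in $W'$, so it is disjoint from $W'$. Hence $W'\subset G=\{\tilde v>0\}$.

The function $w=\tilde v+d\,\mathbf 1_{W'}$ is a subsolution of \eqref{EL}. To see this, test the difference of the two equations with $\zeta\min\{d/\delta,1\}\mathbf 1_{W'}$, where $\zeta\geq0$, and let $\delta\to0$. Therefore $w^+\in W^{1,p}_0(G)$ and $R(w^+)\le\lambda_2=\lambda_1(G)$. By the simplicity of $\lambda_1(G)$, $w^+$ is a multiple of $\tilde v^+$. The two functions agree on the nonempty set $G\setminus W'$, so $d=0$ in $W'$, a contradiction.

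\step3 \emph{$d$ is not identically zero on $\overline W\cap\{x_2=0\}$.} Suppose it is. Now let $W'$ be the component of $\{d>0\}$ in the upper half-disc that contains $W$. Again $d=0$ on $\partial W'$. Put
\[
\tilde v_a(r,\theta)=\tilde v(r,(\theta-a)^+)\qquad\text{for }a\ge0,\ 0\le\theta\le\pi .
\]
This family is nondecreasing in $a$, and $\tilde v_a$ agrees with a rotation of $\tilde v$ where $\theta>a$.

For $x=(r,\theta)\in W'$, let $(\theta',\theta'')$ be the arc of $W'$ through $x$ on the circle of radius $r$. Then $\tilde v(x)<v(x)\le v(r,\theta')=\tilde v(r,\theta')$. Hence $\alpha(x)=\min\{a:\tilde v_a(x)\ge v(x)\}$ is well defined, and
\begin{equation}\label{alpha}
0<\alpha(x)\le\theta-\theta' .
\end{equation}

Write $L(w)=|\nabla w|^p-\lambda_2|w|^p$, and let $\mathcal E(\xi,\xi')=|\xi'|^p-|\xi|^p-p|\xi|^{p-2}\xi\cdot(\xi'-\xi)$. This quantity is positive unless $\xi=\xi'$. For $h>0$ and integers $0\le k\le\pi/h$, set
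\[
\phi_k=\big(\min\{v,\tilde v_{(k+1)h}\}-\tilde v_{kh}\big)^+\mathbf 1_{W'} .
\]
This function is Lipschitz, is bounded by $Ch$, and vanishes on $\partial W'$ and where $\theta\le kh$. We may therefore use it as a test function in the equation for $\tilde v_{kh}$, which gives
\[
\int_{W'}\big(L(\tilde v_{kh}+\phi_k)-L(\tilde v_{kh})\big)\,dx\ge\int_{\{kh<\alpha\le(k+1)h\}}\mathcal E(\nabla\tilde v_{kh},\nabla v)\,dx-Ch^{\min\{p,2\}} .
\]
Sum over $k$. The left-hand sides telescope, and the total error is $O(h^{\min\{p,2\}-1})$. Letting $h\to0$, we obtain from Fatou's lemma
\begin{equation}\label{calib}
\int_{W'}\big(L(v)-L(\tilde v)\big)\,dx\ge\int_{W'}\mathcal E\big(\nabla\tilde v_a|_{a=\alpha(x)},\nabla v\big)\,dx\ge0 .
\end{equation}
The same argument applies with the nonincreasing family $v(r,\min\{\theta+a,\pi\})$, and with $\theta''$ in place of $\theta'$. It gives $\int_{W'}(L(\tilde v)-L(v))\,dx\ge0$. So the middle term of \eqref{calib} is zero.

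In $W'\cap\mathcal A$ the derivatives $v_\theta$ and $\tilde v_\theta$ are negative, so $\alpha<\theta-\theta'$ and $\alpha$ is of class $C^1$ there. Differentiating $v(x)=\tilde v_{\alpha(x)}(x)$ and using $\mathcal E=0$, we find $\nabla\alpha=0$. Thus $\alpha$ is constant on an arc $(\theta',\theta'')$, which contradicts \eqref{alpha} as $\theta\downarrow\theta'$.

\step4 \emph{The nodal line of $v$.} Let $g=-v_\nu$ and $\tilde g=-\tilde v_\nu$ on $\partial\D$. Suppose that $g-\tilde g$ takes both signs for $0<\theta<\pi/2$. Then two distinct components of $\{d\neq0\}\cap\D_{++}$ reach the circular side of $\D_{++}$. By Steps 2 and 3, each of them also reaches both straight sides, at points where $d\neq0$. This is impossible: two disjoint connected open subsets of a Jordan domain cannot both be joined to three given disjoint boundary arcs. (Adding a vertex outside the domain would give a planar embedding of $K_{3,3}$.)

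So $g-\tilde g$ has constant sign on $(0,\pi/2)$. As $g+\tilde g\ge0$ there, the same is true of $|g|^p-|\tilde g|^p$. The Pohozaev identity for translations, valid for solutions in $C^1(\overline\D)$ \cite{DMS}, states that $\int_{\partial\D}|v_\nu|^p\nu\,d\mathcal H^1=0$. Its first component is
\[
\int_0^{\pi/2}\big(|g|^p-|\tilde g|^p\big)\cos\theta\,d\theta=0 .
\]
Hence $|g|=|\tilde g|$ on $(0,\pi/2)$. Since $g(0)>0>g(\pi)$, we have $g=\tilde g>0$ near $\theta=0$.

In $\{\nabla v\ne0\}$, the function $d$ solves a linear equation whose leading coefficients are comparable to $(|\nabla v|+|\nabla\tilde v|)^{p-2}$, and whose zero-order coefficient is bounded by $C(1+|v|^{p-2})$. By (UC), $d=0$ in the component of this set that contains $\mathcal A$. By Theorem \ref{payne}, this component contains the nodal line of $v$. On the vertical diameter $d=2v$. So the part of the nodal line lying on that diameter is nonempty, open and closed in the nodal line. The nodal line is therefore the vertical diameter, contrary to our assumption.

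We conclude that the nodal line of $v$ is a diameter, and that $\lambda_2=\lambda_1(\D^+)$. By the monotonicity of $v$ in $\theta$, it is the vertical one.

\step5 \emph{The nodal line of $u$.} Since $\nabla v\neq0$ on the nodal line, there is a positive continuous function $s_0(r)$ on $(0,1)$ such that $0<s_0(r)<\max_{|x|=r}u$, and $u^*_\theta\ne0$ wherever $0<u^*<s_0(r)$. On each circle $u$ and $u^*$ are equimeasurable. It follows that $u_\theta\neq0$ wherever $0<u<s_0(r)$.

Let $0<s<s_0(r)$, and let $u(r,\theta_1)=u(r,\theta_2)=s$ at two distinct points. Let $\rho$ be the reflection that exchanges them. The polarization of $u$ equals $\max\{u,u\circ\rho\}$ on one side of the axis of $\rho$, and $\min\{u,u\circ\rho\}$ on the other. It preserves the $L^p$ norms of $u^\pm$ and of their gradients. By Proposition \ref{locmin}, it is therefore of class $C^1$ where it is positive. This forces
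\[
u_\theta(r,\theta_1)=-u_\theta(r,\theta_2),\qquad u_r(r,\theta_1)=u_r(r,\theta_2).
\]
By the first identity, the value $s$ is taken exactly twice on the circle. By both identities and the implicit function theorem, the midpoint of the arc $\{u>s\}$ has zero derivatives with respect to $r$ and $s$. It is thus constant on the connected set $\{0<r<1,\ 0<s<s_0(r)\}$.

Letting $s\to0$, we see that $\{u>0\}$ is a half-disc. So $u^+$ and $u^-$ are first eigenfunctions of complementary half-discs. By simplicity, each is a multiple of the reflection of the other. The multiple is $1$, because $\nabla u$ is continuous and nonzero on the diameter.
\end{proof}

\end{document}
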